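\documentclass{amsart}

\usepackage{amssymb}
\usepackage{algpseudocode}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{alg}[theorem]{Algorithm}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{example}{Example}
\numberwithin{theorem}{section}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fP}{\mathfrak{P}}
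\newcommand{\ol}{\overline}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Nr}{N}
\DeclareMathOperator{\nrd}{nrd}
\DeclareMathOperator{\trd}{trd}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GU}{U}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\sgen}{sgen}

\begin{document}

\title[Strong approximation in polynomial time]{Strong approximation in polynomial time and isometries of hermitian lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that for every fixed simply connected simple group over a number field, the points whose existence is asserted by the strong approximation theorem can be found in expected polynomial time.
No unproved hypothesis and no oracle is used.
This yields isometries between indefinite hermitian lattices, chains of neighbours in definite special genera and short words in congruence quotients of cocompact arithmetic groups.
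\end{abstract}

\maketitle

\section{Introduction}

Many questions about lattices over number rings are settled by first solving them over all completions.
The way back to the number field is provided by the strong approximation theorem of Eichler, Kneser and Platonov \cite[Theorem 7.12]{PR}.
It concerns a simply connected, absolutely almost simple group $G$ over a number field $K$ and a finite set $S$ of places, at one of which $G$ is noncompact.
It says that congruences which can be solved in $G$ locally outside $S$ can be solved in $G(K)$.

For hermitian lattices, this is the reason why an indefinite special genus is a single isometry class and why iterated neighbours reach every class of a definite special genus \cite{Schiemann}.
The special genera themselves are known.
G.~Shimura \cite{Shimura} expressed them through local determinant groups, and M.~Kirschmer \cite{Kirschmer} determined these groups at all places.
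These results tell when an isometry exists, but they do not produce one.
The difficulty lies with anisotropic groups, which have no unipotent elements from which solutions could be assembled.

F.~Grunewald and D.~Segal \cite{GS} showed that orbit problems for arithmetic groups are decidable.
A.~Gorodnik and A.~Nevo \cite{GN} bounded the height of the smallest solution of a congruence by a power of the modulus, and H.~Li and G.~Margulis \cite{LM} gave polynomial height bounds for equivalences of quadratic forms.
A search within such bounds takes exponential time.
Faster methods are known for quaternion algebras.
For the groups behind the Lubotzky--Phillips--Sarnak graphs there is the heuristic algorithm of \cite{PLQ} and an algorithm of N.~T.~Sardari \cite{Sardari}, which assumes fast factoring and a conjecture on sums of two squares.
Related problems, in which the quaternion algebra varies, were treated heuristically in \cite{KLPT,Page} and under the generalized Riemann hypothesis in \cite{Wes}.

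Our main result is Theorem \ref{main}.
For every fixed pair $(G,S)$, it solves congruences to a factored modulus in expected polynomial time, unconditionally.
Exceptional groups and groups of division algebras of any degree are included.
The exponent of the running time depends on $G$, and we make no attempt to keep it small.
Section 7 combines the theorem with the determinant groups of \cite{Kirschmer} to construct isometries between hermitian lattices of fixed rank over a fixed field.
In rank at least $3$, the hermitian space is part of the input.

The proof has two parts.
Section 3 reduces the problem to finding a single noncentral element in a principal congruence subgroup of unfactored level.
Such elements are then constructed in the minimal simple groups; similar reductions to small subgroups appear in \cite{Clozel,GG}.
For quaternion algebras, Section 4 gives a descent on the level.
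It uses digit expansions as in the polynomial selection of the number field sieve.
For division algebras of odd prime degree, Section 5 follows the idea of Dirichlet's proof of the three squares theorem.
An auxiliary prime is used to build an algebra which contains the desired element and has the correct completions.
This algebra is then recognized by lattice reduction, much as in \cite{IRS}.

\section{Simple groups over local fields}

Let $K$ be a number field with ring of integers $\oo$.
Let $G\subseteq\SL_r$ be a simply connected, absolutely almost simple $K$-group with Lie algebra $\fg$.
Let $S$ be a finite set of places containing the infinite ones, such that $G(K_v)$ is noncompact for some $v\in S$.
We write $R$ for the ring of $S$-integers, $\Gamma=G(R)$, and $\Gamma(a)$ for the kernel of reduction modulo $aR$.
For a rational prime $p$ put
\[ K_p=\prod_{\fp\mid p,\ \fp\notin S}K_\fp \quad\mbox{and}\quad R_p=\prod_{\fp\mid p,\ \fp\notin S}\oo_\fp\:. \]
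The phrase \emph{almost all $p$} excludes a fixed finite set of primes.
This set contains the primes $p\le 2r$, the primes which lie below $S$ or ramify in $K$, and those at which the reduction of $G$ is not semisimple with simple Lie algebra.
An element of $G(R_p)$ is \emph{$p$-noncentral} if it is noncentral modulo every $\fp\mid p$.

An algorithm is \emph{efficient} if it is a Las Vegas algorithm whose expected running time and whose output length are polynomial in the length of the input.
A precision $p^e$ counts as $e\log p$ bits.
The data $K,G,S$ are fixed.
All constants, and the finite tables which our algorithms consult, may depend on them.
We freely use that LLL reduction, linear algebra over $\Z$, and factoring polynomials over finite fields and number fields are efficient.

A subset of $\Q_p^s$ is \emph{definable} if it is given by a fixed first order formula in the language of valued fields, with rational parameters.
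It is handed to an algorithm by giving $p$ and the parameters.
A basis of $K$ lets us apply this notion to $K_p$ and $G(K_p)$.

\begin{lemma}\label{solver}
Let $Y\subseteq\Q_p^s$ be definable.
One can efficiently decide whether $Y$ is empty and, if it is not, compute a point of $Y$ to a given precision.
If $Y$ is a nonempty open subset of a definable set $Z$, one can efficiently compute a ball $B$ with rational centre such that $\emptyset\ne B\cap Z\subseteq Y$.
\end{lemma}
\begin{proof}
Consider a formula with $p$-adic variables $x$ and a variable $\xi\in\F_p$.
For large $p$, it is equivalent by \cite{Pas} to a Boolean combination of polynomial equations $f_i(x)=0$, Presburger conditions on the valuations of the $f_i(x)$, and ring formulas over $\F_p$ in $\xi$ and the leading digits of the $f_i(x)$.
Once irreducible polynomials over $\F_p$ of finitely many degrees are chosen, each ring formula and its negation are equivalent to the solvability of polynomial systems of fixed size \cite[(2.7)]{CDM}.
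A solution of such a system can be found efficiently \cite{HW}.
So for rational $x$ we can decide whether some $\xi$ satisfies the formula, and find one.
For each of the remaining primes, \cite{Mac} reduces a formula to conditions that some $f_i(x)$ be powers of a fixed exponent, and we can try all $\xi$.

This decides whether $Y$ is empty.
Next apply the same description to the condition $Y\cap z^{-1}\Z_p^s\ne\emptyset$ with $z=p^k$.
Once $k$ exceeds a bound linear in the input length, the valuations of the $f_i$ are linear in $k$ and their leading digits are constant.
Hence the condition is periodic in $k$ beyond such a bound.
It is also monotone in $k$.
So a nonempty $Y$ has a point whose poles are linearly bounded, and the first paragraph finds the digits of such a point one at a time.
For the last claim, apply this to the set of pairs $(y,z)$ with $y\in Y$, $z\ne0$ and $(y+z^{-1}\Z_p^s)\cap Z\subseteq Y$.
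\end{proof}

\begin{lemma}\label{weak}
There is an integer $\nu\ge1$ with the following property.
Given a definable open set $Y\subseteq G(K_p)^s$ which contains a tuple of $\nu$-th powers, one can efficiently find a point of $Y\cap G(K)^s$.
\end{lemma}
\begin{proof}
Let $T$ be the centralizer of the generic element of $\fg$.
It is a torus over the function field $k$ of $\fg$, split by an extension $F/k$ of some degree $\nu$.
The torus $\Res_{F/k}T_F$ is open in an affine space, and the composite $T\to\Res_{F/k}T_F\to T$ of inclusion and norm is the $\nu$-th power map.
Spread this out over a dense open set $\fg^\circ$ of regular semisimple elements.
We obtain an open subset $U$ of an affine space over $K$ and a dominant morphism $\varphi\colon U\to G$.
For each prime $\fp$, the set $P=\varphi(U(K_\fp))$ contains $t^\nu$ whenever $t\in G(K_\fp)$ centralizes an element of $\fg^\circ(K_\fp)$.

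Every semisimple element has arbitrarily close conjugates $t$ of this kind.
So every $\nu$-th power lies in the closure of $P$.
Since $P$ has interior points, $PP^{-1}$ is a neighbourhood of $1$.
Thus every $\nu$-th power is of the form $\varphi(u_1)\varphi(u_2)\varphi(u_3)^{-1}$.
The preimage of $Y$ under this map is therefore a nonempty definable open subset of an affine space, and Lemma \ref{solver} gives a rational point in it.
\end{proof}

We write $(x,y)=xyx^{-1}y^{-1}$ and put $C=4[K:\Q]\dim G$.
For $x\in G(K_p)$ let
\[ W_x\colon G(R_p)^{2C}\to G(K_p),\quad (g_i,h_i)_i\mapsto\prod_{i=1}^C g_ixg_i^{-1}\cdot h_ix^{-1}h_i^{-1}\:. \]

\begin{lemma}\label{bounded}
\begin{enumerate}
\item For almost all $p$ there are nilpotent $X_1,\dots,X_C\in\fg(R_p)$ such that every element of $G(R_p)$ equals $\prod_i\exp(t_iX_i)$ for some $t_i\in\Z_p$.
\item For almost all $p$ and all $p$-noncentral $x$, the image of $W_x$ is $G(R_p)$.
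\item For all $p$ and all noncentral $x\in G(K)$, the image of $W_x$ is a neighbourhood of $1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\bG=\Res_{K/\Q}G$ and $d=\dim\bG$.
Suppose $f_1,\dots,f_d$ are polynomial curves in $\bG$ over $\Z_p$ of bounded degree, such that $f_i(0)=1$ and the $f_i'(0)$ form a $\Z_p$-basis of $\fg(R_p)$.
The map $F(t)=f_1(t_1)\cdots f_d(t_d)$ is \'etale at $0$.
For large $p$ it is thus \'etale at half of the points of $\F_p^d$ or more.
By B\'ezout's theorem, $F(\F_p^d)$ is at least a fixed proportion of $\bG(\F_p)$.
The nontrivial irreducible characters of this group have degree at least $(p-1)/2$ by \cite{LS}.
Hence $F(\F_p^d)^3=\bG(\F_p)$ for large $p$ by Gowers' trick \cite[Corollary 1]{NP}.
By Hensel's lemma, $F(p\Z_p^d)$ is the kernel of reduction.
So $F(\Z_p^d)^4=G(R_p)$, and it suffices to find suitable curves.

A $\Z_p$-submodule of $\fg(R_p)$ which is stable under $G(R_p)$ is stable under $\ad X$ for every nilpotent $X\in\fg(R_p)$, as one sees by interpolating the polynomial $\Ad\exp(tX)$.
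So the span of the nilpotent elements is a subalgebra.
It contains the nilradicals of two opposite Borel subalgebras and hence equals $\fg(R_p)$.
This proves (1).

For (2) use the curves $g(\exp(tX),x)g^{-1}$ with $g\in G(R_p)$ and $X$ nilpotent.
Their tangent vectors $\Ad(g)(X-\Ad(x)X)$ span an ideal.
Modulo $p$, this ideal has nonzero projection to each simple factor, so it is all of $\fg(R_p)$.
In (3) the same vectors, now with arbitrary $X$, span $\fg(K_p)$, and the inverse function theorem applies.
\end{proof}

\begin{lemma}\label{large}
\begin{enumerate}
\item For almost all $p$, every coset in $G(K_p)/G(R_p)$ contains a product of $C$ unipotent elements.
\item Let $T$ be a finite set of places and $B>1$.
For $g\in G_T=\prod_{v\in T}G(K_v)$ put $\|g\|=\prod_v\max_{i,j}|g_{ij}|_v$.
There is a compact set $\Omega\subseteq G_T$ such that for each $g\notin\Omega$ some $\omega\in\Omega$ satisfies $\|\omega^{-1}g\|\le\|g\|/B$.
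\end{enumerate}
\end{lemma}
\begin{proof}
It suffices to treat one place.
In (1) the group is unramified and simply connected.
The cocharacter lattice of a maximal split torus has as a basis the sums over the Galois orbits of simple coroots.
Each of these factors through a homomorphism from $\SL_2$, so its values are products of four unipotent elements.
The claim follows from the Iwasawa decomposition.

For (2), fix $\varpi\in K_v$ with $0<|\varpi|<1$.
The Cartan decomposition gives $g=k_1\lambda(\varpi)k_2$, where the $k_i$ lie in a fixed compact set and $\lambda$ is a cocharacter of a maximal split torus.
Then $\log\|g\|=F(\lambda)+O(1)$, where $F$ is a maximum of linear forms and is positive away from $0$.
Take $\omega=k_1\lambda_0(\varpi)$, with $\lambda_0$ a cocharacter closest to $t\lambda/|\lambda|$ for a large constant $t$.
\end{proof}

\section{Lifting from congruence quotients}

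An instance of the \emph{approximation problem} for $(G,S)$ consists of a matrix $A\in K^{r\times r}$, a positive integer $a$, and the list of primes which divide $a$ or the denominator of $A$.
The task is to find an element of
\[ G(K)\cap(A+aR^{r\times r}) \]
or to report that there is none.
In this section we reduce it to the following property.

\begin{definition}
The group $G$ has property $(N)$ if there are an integer $m\ge1$ and an efficient algorithm which, given a positive integer $a$ and a prime $p\nmid am$, returns a $p$-noncentral element $x\in G(\oo[1/m])$ with $x\equiv1\pmod{a\oo[1/m]}$.
\end{definition}

\begin{remark}\label{transfer}
No factorization of $a$ is supplied here.
Since $m$ may be enlarged, property $(N)$ depends neither on $S$ nor on the embedding of $G$.
Suppose $H$ has property $(N)$ over a finite extension $K'/K$ and $\Res_{K'/K}H\to G$ is a homomorphism with finite kernel.
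This homomorphism extends over some $\oo[1/m]$, and modulo almost all primes the preimage of the centre is central.
So $G$ has property $(N)$ as well.
\end{remark}

\begin{lemma}\label{comm}
There is a finite set $\Delta\subseteq\Gamma$ such that for almost all $p$ and all $p$-noncentral $x,y\in G(K)$, one of the commutators $(x,\delta y\delta^{-1})$ with $\delta\in\Delta$ is $p$-noncentral.
Denote it by $x\diamond y$.
For nonzero $a,b\in R$ the following hold.
\begin{enumerate}
\item If $x\in\Gamma(a)$ and $y\in\Gamma(b)$, then $x\diamond y\in\Gamma(ab)$.
\item If $x^{\pm1}\in1+ab^{-1}R^{r\times r}$ and $y\in\Gamma(b^2)$, then $x\diamond y\in\Gamma(a)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $Z\subseteq\bG=\Res_{K/\Q}G$ be the closed set of elements which are central in some geometric factor.
For $x,y\notin Z$, the condition $(x,\delta y\delta^{-1})\notin Z$ defines a nonempty open set of $\delta\in\bG$.
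It meets the Zariski dense subgroup $\Gamma$.
Since $(\bG\setminus Z)^2$ is noetherian, finitely many $\delta\in\Gamma$ suffice for all pairs $x,y$.
They then suffice modulo almost all $p$.
Both congruences follow from the identity
\begin{equation}\label{eq:comm}
(x,y)-1=\bigl((x-1)(y-1)-(y-1)(x-1)\bigr)x^{-1}y^{-1}\:.\qedhere
\end{equation}
\end{proof}

The bit length of $x\diamond y$ is at most a constant multiple of that of $x$ and $y$.
So the operation can be nested to logarithmic depth.

\begin{proposition}\label{good}
Suppose $G$ has property $(N)$.
For almost all $p$, given $e\ge1$, an element $g\in G(R_p)$ modulo $p^e$ and a positive integer $a$ prime to $p$, one can efficiently find $\gamma\in\Gamma(a)$ with $\gamma\equiv g\pmod{p^e}$.
The factorization of $a$ is not needed.
\end{proposition}
\begin{proof}
First, we can find a $p$-noncentral element of $\Gamma(a)$ for any such $a$.
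Indeed, property $(N)$ gives $x$ with $x^{\pm1}\in1+am^{-k}R^{r\times r}$ and $k$ polynomially bounded.
Start with a fixed noncentral $y\in\Gamma(m)$ and replace $y$ by $y\diamond y$ until $y\in\Gamma(m^{2k})$.
This takes $O(\log k)$ steps, and then $x\diamond y\in\Gamma(a)$.

By Lemma \ref{solver}, compute elements $X_i$ as in Lemma \ref{bounded}(1) modulo $p^e$.
Unipotent elements are $\nu$-th powers.
So for all $i$ and all $j\ge0$ with $2^j<p^e$, Lemma \ref{weak} gives
\[ h_{ij}\in G(K)\cap G(R_p)\quad\mbox{with}\quad h_{ij}\equiv\exp(2^jX_i)\pmod{p^e}\:. \]
Let $N$ be the product of the denominators of all $h_{ij}^{\pm1}$.
It is prime to $p$.
Any element of $G(R_p)$ is congruent modulo $p^e$ to a product $h$ in which each $h_{ij}$ occurs at most once.
One finds $h$ by computing the $t_i$ of Lemma \ref{bounded}(1) modulo $p^e$ and writing them in binary.
For all these $h$, the matrices $Nh^{\pm1}$ are integral.

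Only now choose a $p$-noncentral $x\in\Gamma(aN^2)$.
Then $hxh^{-1}\in\Gamma(a)$ for every such $h$.
By Lemmas \ref{solver} and \ref{bounded}(2), write $g$ modulo $p^e$ as a value of $W_x$.
Replacing each argument by a congruent product $h$ yields $\gamma$.
\end{proof}

The finitely many excluded primes are handled by the Solovay--Kitaev method, which was applied to profinite groups in \cite{GaSh,Dinai}.

\begin{proposition}\label{bad}
Fix an integer $c\ge2$ and let $R_c=\prod_{p\mid c}R_p$.
Given $g\in G(R_c)$ modulo $c^e$, one can efficiently find $\gamma\in\Gamma$ with $\gamma\equiv g\pmod{c^e}$.
\end{proposition}
\begin{proof}
Let $X_1,\dots,X_d$ be an $R_c$-basis of $\fg_c=\fg(R_c\otimes\Q)\cap R_c^{r\times r}$.
Replace $c$ by a power such that $c\fg_c\subseteq\sum_i[X_i,\fg_c]$ and such that, for all $j\ge1$, the exponential maps $c^j\fg_c$ onto the kernel of reduction modulo $c^j$.
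Note that $\exp(c^jX)\equiv1+c^jX\pmod{c^{2j-1}}$.

For $e<30$ use a table, which exists by strong approximation.
Otherwise put $j=\lceil2e/5\rceil$.
After a recursive call with exponent $2j+1$, we may assume that $g\equiv1+c^{2j+1}X\pmod{c^e}$ with $X\in\fg_c$.
Solve $cX=\sum_i[X_i,Y_i]$ to this precision.
Recursively find $y_i,z_i\in\Gamma$ which are congruent to $\exp(c^jX_i)$ and $\exp(c^jY_i)$ modulo $c^{2j-1}$.
Since $3j-1\ge e$, Eq.~\eqref{eq:comm} gives $\prod_i(y_i,z_i)\equiv g\pmod{c^e}$.
There are boundedly many recursive calls, each with exponent at most $9e/10$.
\end{proof}

\begin{proposition}\label{reduction}
If $G$ has property $(N)$, then the approximation problem for $(G,S)$ has an efficient solution.
\end{proposition}
\begin{proof}
First, elements $g_p\in G(R_p)$ given modulo $p^e$ at several primes can be lifted simultaneously to $\Gamma$.
Lift at the excluded primes by Proposition \ref{bad}.
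Then correct the result at each other $p$ by Proposition \ref{good}, with a factor that is congruent to $1$ at all the remaining primes in question.

Let $Y_p=G(K_p)\cap(A+aR_p^{r\times r})$.
If $p$ is not in the given list, then $Y_p=G(R_p)$.
Test the listed $Y_p$ by Lemma \ref{solver}, and stop if one of them is empty.
We claim that for each listed $p$ one can find $\gamma_p\in G(R[1/p])$ such that $\gamma_pG(R_p)$ meets $Y_p$.

Suppose $p$ is not excluded.
By the Jacobson--Morozov theorem, a unipotent element is contracted by a cocharacter.
So it has the form $uyu^{-1}$, where $y\in G(R_p)$ and $u$ is a $\nu$-th power.
By Lemmas \ref{large}(1) and \ref{weak}, we can thus find $u_1,\dots,u_C\in G(K)$ such that $\prod_iu_iy_iu_i^{-1}\in Y_pG(R_p)$ for some $y_i\in G(R_p)$.
Let $N$ be the part prime to $p$ of the common denominator of the $u_i^{\pm1}$.
Approximate the $y_i$ by elements $y_i'\in\Gamma(N^2)$, using Proposition \ref{good}.
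Then $\gamma_p=\prod_iu_iy_i'u_i^{-1}$ lies in $G(R[1/p])$.
It lies in the required coset if the precision exceeds a fixed multiple of the pole orders of the $u_i$.

Suppose $p$ is one of the finitely many excluded primes.
Compute the coset $gG(R_p)$ of some $g\in Y_p$.
By strong approximation, the set $\Omega$ of Lemma \ref{large}(2) is covered by finitely many cosets $\delta G(R_p)$ with $\delta\in G(R[1/p])$.
Unless $g$ lies in one of them, one of the $\delta^{-1}$ halves $\|g\|$.
Repeating this gives $\gamma_p$.

Apply the claim to the listed primes in turn, each time with $Y_p$ replaced by $\gamma^{-1}Y_p$, where $\gamma$ is the product of the elements found so far.
As $\gamma$ is integral at $p$, we can reduce $\gamma^{-1}A$ modulo $aR_p$, so the instances do not grow.
In the end $\gamma^{-1}Y_p$ meets $G(R_p)$ for all $p$.
Choose $g_p$ in these intersections for the listed $p$, and lift them to $\gamma'\in\Gamma$ modulo powers $p^e$ with $p^e\gamma\in aR_p^{r\times r}$.
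Then $\gamma\gamma'$ is a solution.
\end{proof}

\begin{remark}\label{open}
By Lemma \ref{solver} and the Chinese remainder theorem, the congruence conditions at the listed primes may be replaced by any nonempty definable open subsets of the groups $G(K_p)$.
\end{remark}

\section{Quaternion algebras}

\begin{proposition}\label{quat}
The norm one group $\SL_1(B)$ of a quaternion algebra $B$ over $K$ has property $(N)$.
\end{proposition}
\begin{proof}
Let $B$ be generated by $i,j$ with $i^2=\alpha$, $j^2=\beta$ and $ij=-ji$, where $\alpha,\beta\in\oo$.
Embed $G=\SL_1(B)$ by its action on the order $\oo[i,j]$.
Take $R=\oo[1/m]$ for some $m$ such that $\Gamma$ is infinite.
The coefficients $\sigma_0,\dots,\sigma_3$ of
\[ w(t)=(t+i)(t+j)^2=\beta i+(\beta+2ij)t+(i+2j)t^2+t^3 \]
form a basis of $B$.
Fix a positive integer $c$ and $\sigma_k^*\in\oo[i,j]$ with $\trd(\sigma_k^*\sigma_l)=c\delta_{kl}$.
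For $a\in\oo$ let $|a|$ be the largest absolute value of a coordinate of $a$ in a fixed integral basis.
For almost all $p$ and all $a\in\oo$ prime to $p$, we construct a $p$-noncentral element of $\Gamma(a)$ by recursion on $|a|$.
One fixed noncentral element serves for all $a$ with $|a|$ below a constant.

Let $q=4[K:\Q]$ and assume $p>q+1$.
Among the first $q+1$ integers above $|a|^{1/4}$ there is some $t$ for which $t^2-\alpha$ and $t^2-\beta$ are prime to $p$.
Expanding the coordinates of $a$ in base $t$ gives $a=\sum_{k=0}^3a_kt^k$ with $|a_k|<t$.
For $u=(u_0,u_1,u_2)\in\Z^3$ put
\[ y=\sum_{k=0}^3a_k\sigma_k^*+\sum_{k=0}^2u_k(t\sigma_k^*-\sigma_{k+1}^*)\quad\mbox{and}\quad z=y\,w(t)\:. \]
Then $\trd(z)=ca$.
Modulo each $\fp\mid p$, the map $u\mapsto z$ is an affine parametrization of the hyperplane of trace $ca$.
Hence $\nrd(z)(\trd(z)^2-4\nrd(z))$ is a nonzero polynomial of degree $4$ in $u$ modulo $\fp$.
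It vanishes on at most a proportion $4/(q+1)$ of $\{0,\dots,q\}^3$.
So we can choose $u$ in this set such that it vanishes modulo no $\fp\mid p$.

Let $b=\nrd(z)$.
The element
\[ x=-z^2/b=1-cab^{-1}z \]
lies in $G(K)$, has inverse $1-cab^{-1}\ol z$, and is $p$-noncentral.
Moreover
\[ b=\nrd(y)\,(t^2-\alpha)\,(t^2-\beta)^2\:. \]
The three numbers $\nrd(y)$, $t^2-\alpha$ and $t^2-\beta$ are prime to $p$ and of size $O(|a|^{1/2})$.
Three recursive calls and Lemma \ref{comm}(1) give a $p$-noncentral $x'\in\Gamma(b^2)$.
Then $x\diamond x'\in\Gamma(a)$ by Lemma \ref{comm}(2).
The recursion has depth $O(\log\log|a|)$, and each level multiplies the number of calls and the bit length by a constant.
\end{proof}

\section{Division algebras of odd prime degree}

In this section $n$ is an odd prime and $E$ is an \'etale $K$-algebra of dimension $2$.
Let $D$ be an Azumaya $E$-algebra of degree $n$, with an involution $\tau$ whose fixed ring in $E$ is $K$.
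We prove that $\SU(D,\tau)$ has property $(N)$.
For $E=K\times K$, these are the norm one groups of the central simple $K$-algebras of degree $n$.

We first need a way to find prime elements in a field of fixed degree $d$ whose class group and units are not available.
Let $M=\Q(\vartheta)$ be such a field, where $\vartheta$ is an algebraic integer.
Assume that $K\subseteq M$ and, if $E$ is a field, that $E\not\subseteq M$.
Let $O=\Z[\vartheta]$, let $f>1$ be a multiple of $\disc\vartheta$, and let $0\ne b_1\in O$.
Let $P$ be the group of all $\beta\in M^*$ which lie in $1+fO\otimes\Z_\ell$ for every prime $\ell\mid f$.
Finally, let $\log Q$ be an upper bound for the bit length of these data.

\begin{proposition}\label{primes}
Fix $c_0>0$ and suppose that $\zeta_M$ has no zero in $[1-c_0/\log Q,1)$.
In expected time polynomial in $\log Q$, one can find $b\in O\cap b_1P$ of bit length $O(\log Q)$ such that the part of $b\oo_M$ prime to $f$ has the form $\fa^n\fP$.
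Here $\fP$ is a prime of degree one, which is inert in $ME$ if $E$ is a field.
The rational primes below $\fa\fP$ are found as well.
\end{proposition}
\begin{proof}
Let $X$ be a large fixed power of $Q$, and let $\sigma$ run over the complex embeddings of $M$.
We start with an observation on lattice points.
Suppose $\fb$ is a fractional ideal, $\Lambda$ is a lattice with $f^2\fb\subseteq\Lambda\subseteq\fb$, and $\rho_\sigma=\rho_{\ol\sigma}>0$ satisfy $\prod_\sigma\rho_\sigma\ge X\Nr\fb$.
Minkowski's theorem gives a nonzero $\xi\in f^2\fb$ such that $\xi,\xi\vartheta,\dots,\xi\vartheta^{d-1}$ are as short as we like in the norm $\max_\sigma|\sigma x|/\rho_\sigma$.
Hence every coset of $\Lambda$ has
\begin{equation}\label{eq:count}
\asymp\ \frac{\prod_\sigma\rho_\sigma}{\operatorname{covol}\Lambda}
\end{equation}
points in the box $|\sigma x|\le\rho_\sigma$, and also in the region $\rho_\sigma/2\le|\sigma x|\le\rho_\sigma$.
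With an LLL basis, one can sample from the coset so that each point of the box has probability at least a constant times the reciprocal of \eqref{eq:count}.

Write $b_1\oo_M=\fc\fb_1$, where $\fb_1$ is the part prime to $f$.
Let $v$ be the covolume of $fO$ and put $Y^d=X^{n+1}\Nr\fc$.
Call $b$ \emph{good} if it is as in the statement, with $|\sigma b|\le Y$ for all $\sigma$ and $2^{-d}X\le\Nr\fa\le X$.

\emph{Sampling.}
By \cite{Bach}, we can draw a factored integer so that each $s\le X$ has probability $\gg1/(s\log X)$.
Draw $d$ such integers $s_1,\dots,s_d$.
Replace each prime factor of $s_k$ by the $k$-th prime of $O$ above it, and give up the trial if it divides $f$ or there is no such prime.
The product $\fa$ equals any given ideal prime to $f$ of norm at most $X$ with probability $\gg1/(X\log^dX)$.
The set $b_1P\cap\fa^n$ is a computable coset of a lattice of covolume $v\Nr(\fc\fa^n)$.
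If $2^{-d}X\le\Nr\fa\le X$, sample $b$ from it with $\rho_\sigma=Y$.
Then test whether $|\Nr b|/\Nr(\fc\fa^n)$ is prime and, if $E$ is a field, whether $\fP$ is inert.
By \eqref{eq:count}, each good $b$ is found with probability $\gg v/(X^2\log^dX)$.
So it suffices to show that there are $\gg X^2/(v\log X)$ good elements.

\emph{Counting.}
Let $H$ be the group of fractional ideals prime to $f$ modulo those generated by elements of $P$.
It is a quotient of the ray class group modulo $f^2$, so $\#H\le Q^{O(1)}$.
Let $h=\#(H/H^n)$.
We count primes $\fP$ of norm at most $X$ which lie in the class of $\fb_1$ in $H/H^n$ and, if $E$ is a field, are inert in $ME$.
This prescribes a Frobenius element $\phi$ in an abelian extension of $M$ of degree $h'\in\{h,2h\}$, all of whose characters have conductor of norm $Q^{O(1)}$.
By \cite[Theorem 1.4]{TZ}, the number of these primes is
\[ \gg\bigl(\operatorname{Li}(X)-\chi(\phi)\operatorname{Li}(X^{\beta_1})\bigr)/h'\:, \]
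where the second term is present only if a real character $\chi$ has an exceptional zero $\beta_1$.
Since $n$ is odd, either $\chi$ belongs to $ME/M$ and $\chi(\phi)=-1$, or $\chi$ is trivial and $X^{\beta_1}\le X/2$ by assumption.
So there are $\gg X/(h\log X)$ such primes, and this remains true after discarding those which divide $f$ or have degree greater than one.

Fix one of them.
There are $h$ classes $[\fa_0]\in H$ with $[\fa_0^n\fP]=[\fb_1]$.
For each, choose $b_0\in b_1P$ generating $\fc\fa_0^n\fP$, and put
\[ \rho_\sigma=\bigl(X^n\Nr(\fc\fP)\bigr)^{1/nd}\,|\sigma b_0|^{-1/n}\:. \]
Then $\prod_\sigma\rho_\sigma=X/\Nr\fa_0$.
By \eqref{eq:count} there are $\gg X/v$ elements $\beta\in P\cap\fa_0^{-1}$ with $\rho_\sigma/2\le|\sigma\beta|\le\rho_\sigma$.
Each $b=b_0\beta^n$ is good, with $\fa=\beta\fa_0$.
It determines $\fP$ and $[\fa_0]$, and it determines $\beta$ up to a root of unity.
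This gives the required number.
\end{proof}

\begin{proposition}\label{division}
The group $\SU(D,\tau)$ has property $(N)$.
\end{proposition}
\begin{proof}
Let $\Sigma$ be the set of primes of $K$ at which $D$ is not split.
They all split in $E$.
If $\Sigma$ is empty, then $D=E^{n\times n}$.
The group then contains the special unitary group of a plane, which has the form $\SL_1(B)$, and we are done by Proposition \ref{quat} and Remark \ref{transfer}.
So assume $\Sigma\ne\emptyset$.
Then $D$ has no nonzero nilpotent elements.

Choose an involution $\tau_0$ on $A=E^{n\times n}$ such that $(A,\tau_0)\cong(D,\tau)$ at the infinite places.
This also holds at all primes outside $\Sigma$, because hermitian forms of the same odd rank over a $p$-adic field are similar.
Fix primes $\fp_1,\fp_2\notin\Sigma$ which split in $E$.
The group $G_0=\SU(A,\tau_0)$ has property $(N)$.
So Proposition \ref{reduction} applies to $G_0$, with $S$ consisting of the infinite places and one prime outside $\Sigma\cup\{\fp_1,\fp_2\}$.
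Fix $\oo_E$-orders $\Lambda_0\subseteq A$ and $\Lambda_D\subseteq D$ which are stable under the involutions.
Let $m$ be a fixed integer divisible by $n$, by all the primes just named, by the discriminants of the two orders over $\Z$, and by all primes excluded for $G_0$.
Let $a$ and $p\nmid am$ be given.

\emph{Step 1: an element of $G_0$.}
We find a $p$-noncentral $\gamma\in G_0(K)\cap(1+a\Lambda_0[1/m])$ whose images in the groups $G_0(K_\fp)\cong\SL_n(K_\fp)$ are regular semisimple, with unramified eigenvalues, for $\fp\in\Sigma\cup\{\fp_1,\fp_2\}$.
We ask that Frobenius permute the eigenvalues
\begin{itemize}
\item as an $n$-cycle for $\fp\in\Sigma$,
\item as a transposition for $\fp_1$,
\item as a transposition or trivially, at our choice, for $\fp_2$.
\end{itemize}
These conditions are open, and they can be met arbitrarily close to $1$.
Let $x$ be given by property $(N)$ for $G_0$.
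By Lemma \ref{bounded}, the conditions pull back under $W_x$ to nonempty open conditions at $p$ and at the fixed primes.
By Remark \ref{open} we can satisfy them with arguments in $G_0(\oo[1/m])$.
The value of $W_x$ is the desired $\gamma$.

\emph{Step 2: an auxiliary field.}
Let $L=E[\gamma]$, and let $\Pi$ be the set of the $2n$ primitive idempotents of $L\otimes_K\ol K$.
The two factors of $E\otimes_K\ol K$ divide $\Pi$ into halves $\Pi_+$ and $\Pi_-$, which are exchanged by $\tau_0$.
An \emph{orientation} is a permutation $o$ of $\Pi$ which is an $n$-cycle on each half and satisfies $\tau_0o\tau_0=o^{-1}$.
The Galois elements preserving the halves induce an $n$-cycle and a transposition on $\Pi_+$, hence all of $S_n$.
So the Galois group acts on $\Pi$ as $S_n$ if $E$ is split and as $S_n\times\langle\tau_0\rangle$ otherwise.
It is transitive on orientations.
Thus the Galois equivariant families $(b_o)_o$ of elements of $\ol K$ form a field $M$ of degree $(n-1)!$ over $K$.
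Compute an integral generator $\vartheta$ of $M$ over $\Q$.

The stabilizer of an orientation is cyclic of order $n$ if $E$ is split.
Otherwise it is dihedral of order $2n$ and its involutions exchange the halves, so that $E\not\subseteq M$.
In both cases it lies in a unique subgroup of index $2$, and this subgroup meets $S_n$ in the alternating group.
So $M/K$ has exactly one quadratic subextension, and $\fp_2$ splits in it for exactly one of the two choices in Step 1.

\emph{Step 3: twisting the multiplication.}
For $e,e'$ in the same half, define $0\le d_o(e,e')<n$ by $o^{d_o(e,e')}(e)=e'$.
Let $\ol A=A\otimes_K\ol K$.
For $b\in M^*$, $x\in e\ol Ae'$ and $y\in e'\ol Ae''$ put
\[ x*y=xy\prod_ob_o^{\,(d_o(e,e')+d_o(e',e'')-d_o(e,e''))/n}\:. \]
All other products of homogeneous elements remain zero.
This is a Brauer factor set.
The rule is Galois equivariant, so it defines a new algebra $A_b$ on the vector space $A$.
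Multiplication by elements of $L$ is unchanged.
Since $d_o(\tau_0e',\tau_0e)=d_o(e,e')$, the map $\tau_0$ is an involution of $A_b$.
Multiplying $e\ol Ae'$ by $\prod_o\beta_o^{\,d_o(e,e')}$ defines an isomorphism
\[ \theta_\beta\colon A_{b\beta^n}\to A_b \]
which commutes with $\tau_0$ and fixes $L$ pointwise.
All this makes sense over any extension of $K$.
In particular, $(A_b,\tau_0)$ is a form of $(A,\tau_0)$, and $\gamma\in\SU(A_b,\tau_0)$.

Let $\fp\in\Sigma$, and let $F$ be the unramified extension of $K_\fp$ of degree $n$.
The orientation which agrees with Frobenius on $\Pi_+$ gives a factor $K_\fp$ of $M\otimes K_\fp$.
The factor of $A\otimes K_\fp$ belonging to $\Pi_+$ is $\End(F)=\bigoplus_kFj^k$ for a generator $j$ of the Galois group of $F$, where $Fj^k$ is the part with $d_o(e,e')=k$.
If $b$ equals $t$ in the factor $K_\fp$ and $1$ in the other factors, the twist is the cyclic algebra with $j^n=t$.
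Every algebra of degree $n$ over $K_\fp$ arises in this way.
So at each prime of $K$ there is a local value of $b$ for which $(A_b,\tau_0)\cong(D,\tau)$.
The set of these values is stable under $n$-th powers and therefore open.

\emph{Step 4: the choice of $b$.}
Let $\chi_\gamma$ be the characteristic polynomial of $\gamma$ over $E$.
Let $N$ be the part prime to $m$ of $|ap\disc(\vartheta)\Nr_{E/\Q}(\disc\chi_\gamma)|$, and put $f=m^3N^2|\disc\vartheta|$.
By Lemma \ref{solver} and the Chinese remainder theorem, find $b_1\in1+N^2\Z[\vartheta]$ such that $(A_{b_1},\tau_0)\cong(D,\tau)$ at all primes dividing $m$.

Do this for both choices in Step 1, and let $\log Q$ bound the length of both sets of data.
We claim that, for a small fixed $c_0$, one of the two fields $M$ satisfies the hypothesis of Proposition \ref{primes}.
By \cite[Lemma 8]{Stark}, a zero of $\zeta_M$ in $[1-c_0/\log Q,1)$ is a zero of $\zeta_k$ for a subfield $k$ which is quadratic over $\Q$.
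By the theorem of Landau and Page \cite[Chapter 14]{Dav}, at most one quadratic field of discriminant $Q^{O(1)}$ has such a zero.
It does not lie in the fixed field $K$ if $c_0$ is small.
If the claim failed, $Kk$ would be a quadratic subextension of both fields, which contradicts Step 2.
So we run the search of Proposition \ref{primes} for both fields in parallel and keep the first result $b$, with its ideals $\fa$ and $\fP$.

\emph{Step 5: an order in $A_b$.}
We define a $\tau_0$-stable order $\Lambda\subseteq A_b$ by its completions at the primes $\fl$ of $K$.
Let $\fq=\fP\cap K$.
\begin{itemize}
\item Let $\fl\mid m$.
Then $b/b_1$ is a local $n$-th power, so $(A_b,\tau_0)\cong(D,\tau)$ at $\fl$.
Take the image of $\Lambda_D$ under an isomorphism.
\item Let $\fl\mid N$.
Locally $b=\beta^n$ with $\beta\equiv1\pmod{N^2}$.
Lagrange interpolation shows that $Ne$ is integral over $\Lambda_0$ at $\fl$ for all $e\in\Pi$.
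Hence $\theta_\beta^{\pm1}$ preserves the completion of $\Lambda_0$.
Take this completion.
It is an order in $A_b$, and $\theta_\beta$ identifies it with the untwisted one.
\item Let $\fl\nmid mN\fq$.
The idempotents $e$ are integral, and locally $b=u\beta^n$ with a unit $u$.
The completion of $\Lambda_0$ is an Azumaya order in $A_u$, as one sees after adjoining an $n$-th root of $u$.
Take its preimage under $\theta_\beta$, with $\beta=1$ if $\fl$ is prime to $\fa$.
\item Let $\fl=\fq$ and $E=K\times K$.
At the infinite places $b$ is an $n$-th power.
By the previous cases, $A_b$ and $D$ thus have the same invariants at all places other than $\fq$.
By reciprocity, $A_b$ splits at $\fq$.
Take a maximal order containing $\gamma$ in one factor, and its image under $\tau_0$ in the other.
\item Let $\fl=\fq$ and let $E$ be a field.
Then $\fq$ is inert in $E$.
So $A_b\otimes K_\fq\cong\End_{E_\fq}(L_\fq)$, and $\tau_0$ is adjoint to a form $\Tr(\lambda x\tau_0(y))$ with $\lambda=\tau_0(\lambda)\in L_\fq^*$.
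Frobenius exchanges the halves of $\Pi$, and it fixes an orientation because $\fP$ has degree one.
It therefore acts on $\Pi/\tau_0$ as a reflection of an $n$-gon.
So the fixed algebra of $\tau_0$ in $L_\fq$ is $K_\fq\times E_\fq^{(n-1)/2}$, and $L_\fq$ is split over every factor but the first.
After scaling by $K_\fq^*$, the element $\lambda$ is a norm from $L_\fq$, so we may assume $\lambda=1$.
The maximal order of $L_\fq$ is then selfdual.
Take its endomorphism ring.
\end{itemize}
The lattice $\Lambda$ differs from $\Lambda_0$ only at known primes, where Lemma \ref{solver} finds completions with the stated properties.
It is Azumaya outside $m$, so it has the same discriminant as $\Lambda_D$.
Further, $\gamma\in1+a\Lambda[1/m]$, and $\gamma$ is noncentral in $\Lambda$ modulo every prime above $p$.
We have also seen that $(A_b,\tau_0)\cong(D,\tau)$ at every place.
By the Hasse principle \cite[Theorem 6.22]{PR}, the two are isomorphic over $K$.

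\emph{Step 6: the isomorphism.}
Write $b=\beta^n$ in $M\otimes\R$, and fix a Euclidean norm on $A\otimes\R$.
Then $\theta_\beta(\Lambda)$ is a subring and a lattice in $A\otimes\R$.
Its covolume is fixed, since its discriminant is.
The powers of a very short element tend to $0$, so such an element is nilpotent and hence zero.
The minimum of the lattice is therefore bounded below.
It follows that an LLL basis and its dual basis are bounded.
In this basis, the multiplication table of $\Lambda$, the matrix of $\tau_0$ and the action of $\oo$ are given by bounded integers.

So only finitely many such data occur, independently of $a$ and $p$.
For each of them we keep an isomorphism with $(D,\tau)$ in a table.
Let $m'$ be a multiple of $m$ such that the finitely many image orders agree with $\Lambda_D$ outside $m'$.
If $p\nmid am'$, the image of $\gamma$ is a $p$-noncentral element of $\SU(D,\tau)\cap(1+a\Lambda_D[1/m'])$.
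\end{proof}

\section{Simply connected groups over number fields}

Let $G$ again be arbitrary.
The next lemma is close to the results on global fields in \cite{GG}.
We include a proof of the form that we need.

\begin{lemma}\label{sub}
Unless $G$ has type $A_{n-1}$ with $n$ prime, it has a proper nontrivial connected semisimple $K$-subgroup.
\end{lemma}
\begin{proof}
Suppose $G$ is not of type $A$.
Let $F/K$ be a totally imaginary quadratic extension with nontrivial automorphism $\sigma$.
Then $G$ is isotropic over $F$ by Harder's theorem \cite[Chapter 6]{PR}.
If $G$ is not quasi-split over $F$, let $P$ be a minimal parabolic $F$-subgroup.
Otherwise let $P$ belong to a proper nonempty set of simple roots which is invariant under all diagram automorphisms.
In both cases $P$ is not a Borel subgroup, and $\sigma(P)$ has the type opposite to $P$.
As $G(F)$ is Zariski dense in $\Res_{F/K}G$, we may conjugate $P$ so that it is opposite to $\sigma(P)$.
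The derived group of $P\cap\sigma(P)$ is the required subgroup.

Now let $G=\SU(D,\tau)$, with $D$ of composite degree $n$ over an \'etale quadratic algebra $E$.
By the Grunwald--Wang theorem there is a cyclic extension $F/K$ of degree $n$ with the following local degrees.
They are as large as possible at the places where $D$ is not split, and at one further prime which splits in $E$.
They equal $1$ at all other places where $G$ is not quasi-split.
Then $E\otimes F$ embeds in $D$ at every place, in such a way that $\tau$ fixes $F$.
Indeed, at a finite place which does not split in $E$, the forms $\Tr(\lambda x\ol y)$ on $E\otimes F$ either take both determinants or are hyperbolic, and the latter can happen only where $G$ is quasi-split.
At the remaining places the claim is clear from the local degrees.
There is then such an embedding over $K$.
This is the theorem of Albert, Brauer, Hasse and Noether if $E$ is split, and \cite[Theorem A(i)]{PrR} if $E$ is a field.
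The derived group of the centralizer of a field strictly between $K$ and $F$ is the required subgroup.
\end{proof}

The main result now follows.

\begin{theorem}\label{main}
Let $G\subseteq\SL_r$ be a simply connected, absolutely almost simple group over a number field $K$.
Let $R$ be the ring of $S$-integers, where $S$ is a finite set of places containing the infinite ones and $G(K_v)$ is noncompact for some $v\in S$.
There is a Las Vegas algorithm which, given $A\in K^{r\times r}$, a positive integer $a$, and the primes dividing $a$ or the denominator of $A$, returns an element of
\[ G(K)\cap(A+aR^{r\times r}) \]
or reports that there is none.
Its expected running time is polynomial in the length of the input.
\end{theorem}
\begin{proof}
By Proposition \ref{reduction}, it suffices to prove property $(N)$.
We use induction on $\dim G$, for all number fields at once.
Type $A_{n-1}$ with $n$ prime is covered by Propositions \ref{quat} and \ref{division}.
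Otherwise take a $K$-simple factor of the subgroup from Lemma \ref{sub}.
Its simply connected cover is $\Res_{K'/K}H$, where $H$ is absolutely almost simple and $\dim H<\dim G$.
Now apply Remark \ref{transfer}.
\end{proof}

\begin{corollary}\label{words}
Suppose $G$ is anisotropic over $K$, and fix a finite generating set of $\Gamma$.
Given a factored integer $a$ and an element of $\Gamma/\Gamma(a)$, as a matrix modulo $a$, one can write this element as a word in the generators in expected time polynomial in $\log a$.
\end{corollary}
\begin{proof}
Theorem \ref{main} gives a lift $\gamma\in\Gamma$.
We have $G_S=\Gamma\Omega_0$ with $\Omega_0$ compact.
Apply Lemma \ref{large}(2) with $T=S$ and with $B$ large in terms of $\Omega_0$.
If $\gamma\notin\Omega$, then some $\delta$ in the finite set $\Gamma\cap\Omega\Omega_0^{-1}$ satisfies $\|\delta^{-1}\gamma\|\le\|\gamma\|/2$.
So $\gamma$ is a product of $O(\log\|\gamma\|+1)$ elements of a fixed finite set, which are found greedily.
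\end{proof}

The corollary applies in particular to unitary groups of division algebras, such as those used in \cite{DMZ} to construct Ramanujan complexes.

\section{Isometries of hermitian lattices over number fields}

Fix a quadratic extension $E/K$ of number fields, a rank $n\ge2$, and a finite set $S$ of places of $K$ containing the infinite ones.
Let $\OO$ be the ring of integers of $E$.
The input in this section consists of
\begin{itemize}
\item a hermitian space $(V,\Phi)$ with orthogonal basis $e_1,\dots,e_n$ and nonzero values $a_i=\Phi(e_i,e_i)\in\oo$, such that $\SU(V)$ is noncompact at some $v\in S$,
\item two $\OO$-lattices $L,L'$ and a positive integer $N$ such that both lattices lie between $N\OO^n$ and $N^{-1}\OO^n$,
\item the prime factorization of $Na_1\cdots a_n$.
\end{itemize}
If $n=2$, we assume in addition that $V$ is fixed.
Recall that $L'$ lies in the special genus $\sgen(L)$ if there is some $\sigma\in\GU(V)$ such that $\sigma(L')_\fp$ and $L_\fp$ are equivalent under $\SU(V_\fp)$ for all $\fp$.
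Since $E$ is fixed, LLL reduction and a finite table solve the principal ideal problem in $E$ efficiently, and units can be expressed in fundamental units by taking logarithms.

\begin{lemma}\label{ternary}
There are a finite list of ternary Gram matrices and an integer $c\ge1$ with the following property.
Given a diagonal form $\langle a_1,a_2,a_3\rangle$ with factored entries, one can efficiently compute a similitude onto a listed form whose matrix is invertible over $\OO_\fp$ for all $\fp\nmid ca_1a_2a_3$.
\end{lemma}
\begin{proof}
Multiply the form by $a_1a_2a_3$, and call the new entries $a_i'$.
The determinant is now a norm, so there are selfdual lattices at all primes.
By Lemma \ref{solver}, compute a selfdual lattice $\Lambda$ which equals $\OO^3$ away from $a_1a_2a_3$.
Put $|x|^2=\sum_\sigma\sum_i|\sigma a_i'|\,|\sigma x_i|^2$, where $\sigma$ runs over the embeddings of $E$.
Then $\Lambda$ has a fixed covolume, and $|\sigma\Phi(x,y)|\le|x||y|$.
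Let $x$ be the first vector of an LLL basis.

If $\Phi(x,x)\ne0$, then $|x|\ge1$, so the whole basis is bounded.
Three of its vectors are independent over $E$.
Their Gram matrix is integral and bounded, so they span a sublattice of bounded index.

If $\Phi(x,x)=0$, rescale $x$ so that $\Lambda\cap Ex=\fa x$, with $\fa$ from a fixed set of ideal class representatives.
As $\Lambda$ is selfdual, we can write $\Lambda=(\fa x\oplus\ol\fa^{\,-1}y)\perp\fb z$, where $\Phi(x,y)=1$ and $\fb$ is from the same set.
We bound $\Phi(y,y)$ by adding an element of $\fa\ol\fa x$ to $y$, and $\Phi(z,z)$ by multiplying $z$ with a unit.
Again only finitely many Gram matrices occur.
\end{proof}

\begin{proposition}\label{SU}
Suppose $L_\fp$ and $L'_\fp$ are equivalent under $\SU(V_\fp)$ for all $\fp\notin S$.
Then one can efficiently find $\sigma\in\SU(V)$ with $\sigma(L')_\fp=L_\fp$ for all $\fp\notin S$.
\end{proposition}
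\begin{proof}
For fixed $V$, this follows from Theorem \ref{main} and Remark \ref{open}.
So let $n\ge3$.
Order the basis such that the special unitary groups of the spaces $W_j=\langle e_1,e_2,e_j\rangle$, $j\ge3$, are noncompact at $v$.
This is a restriction only if $v$ is real and $E_v$ is a field, and then it suffices that $a_1$ and $a_2$ have opposite signs.

Every element of $\SU(V_\fp)$ is a product of a bounded number of elements of the groups $\SU(W_{j,\fp})$, taken in a fixed order.
To see this, let $V_j=\langle e_1,\dots,e_j\rangle$ with $j\ge4$.
Suppose $g\in\SU(V_{j,\fp})$ maps $e_j$ to $x+\lambda e_j$, where $x\in V_{j-1,\fp}$ and $\lambda\ol\lambda\ne1$.
The plane $\langle e_1,e_2\rangle_\fp$ contains a vector $x'$ with $\Phi(x',x')=\Phi(x,x)\ne0$.
By Witt's theorem, some $h\in\SU(V_{j-1,\fp})$ maps $x$ to $x'$, and some $h'\in\SU(W_{j,\fp})$ maps $x'+\lambda e_j$ to $e_j$.
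Then $h'hg\in\SU(V_{j-1,\fp})$.
These elements $g$ form a dense open set, so every element is a product of two of them.
The claim follows by induction.

Identify each $\SU(W_j)$ with one of finitely many fixed groups by Lemma \ref{ternary}.
For each rational prime below a divisor of $cNa_1\cdots a_n$, Lemma \ref{solver} gives a nonempty ball for each factor such that all products of elements of these balls map $L'$ to $L$ locally.
Apply Theorem \ref{main} to each factor, and let $\sigma$ be the product of the results.
At all other primes outside $S$, every factor preserves $\OO_\fp^n=L_\fp=L'_\fp$.
\end{proof}

Let $U$ be a fixed set of representatives for the units of $\OO$ of relative norm $1$, modulo their squares.

\begin{alg}\label{alg}\mbox{}
\begin{algorithmic}[1]
\Require{The data $V,L,L',N$ described above.}
\Ensure{If $L'\in\sgen(L)$, some $\sigma\in\GU(V)$ with $\sigma(L')_\fp=L_\fp$ for all $\fp\notin S$. Otherwise \textbf{false}.}
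\State Compute the ideal generated by the determinants of all $\OO$-linear maps $L'\to L$.
\State Find a generator $\delta$ of this ideal with $\delta\ol\delta=1$. If there is none, return \textbf{false}.
\For{$u\in U$}
\State Let $\rho=\operatorname{diag}(\delta u,1,\dots,1)$.
\If{$\rho(L')_\fp$ and $L_\fp$ are equivalent under $\SU(V_\fp)$ for all $\fp\mid N$}
\State Apply Proposition \ref{SU} to $L$ and $\rho(L')$, with result $\sigma'$.
\State \Return $\sigma'\rho$.
\EndIf
\EndFor
\State \Return \textbf{false}.
\end{algorithmic}
\end{alg}

\begin{proof}[Proof of correctness]
Whether $\sigma\in\GU(V)$ makes $\sigma(L')$ locally equivalent to $L$ under the special unitary groups depends only on $\det\sigma$.
If it does, then $\det\sigma$ generates the ideal of line 1, so $\det\sigma=\delta u$ for a unit $u$ of norm $1$.
For any unit $\varepsilon$ of norm $1$, the element $\varepsilon^2=\varepsilon/\ol\varepsilon$ is the determinant of an automorphism of every $L_\fp$, by \cite[Theorem 3.7]{Kirschmer}.
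Hence it suffices to try $u\in U$.
At primes not dividing $N$ we have $\rho(L')_\fp=L_\fp$.
The tests in line 5 are instances of Lemma \ref{solver}, so the algorithm is efficient.
\end{proof}

\begin{corollary}
For the input described above, the following can be done in expected polynomial time.
\begin{enumerate}
\item If $V$ is indefinite, decide whether $L\cong L'$ and, if so, compute an isometry.
\item Fix a prime $\fp$ with $\fp\OO=\fP\ol\fP$ and $\fP\ne\ol\fP$.
If $L_\fp$ is modular and $L'\in\sgen(L)$, compute a chain $L=L_0,L_1,\dots,L_t$ of $\fP$- and $\ol\fP$-neighbours, together with an isometry $L'\to L_t$.
\end{enumerate}
\end{corollary}
\begin{proof}
For (1), run Algorithm \ref{alg} with $S$ the set of infinite places.
For (2), add $\fp$ to $S$ and put $L_t=\sigma(L')$.
This lattice differs from $L$ only at $\fp$.
A modular $\OO_\fp$-lattice of given scale is determined by its component at $\fP$.
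Passing to a maximal sublattice or a minimal overlattice of that component gives a $\fP$- or a $\ol\fP$-neighbour.
So the elementary divisors of $L_t$ with respect to $L$ yield the chain.
\end{proof}

\begin{example}
Let $K=\Q$, $E=\Q(i)$ and $V=\langle1,1\rangle$.
Then $\SU(V)$ is the norm one group of Hamilton's quaternions, and we carry out one step of the descent from Section 4.
Here $\alpha=\beta=-1$, and one can take $c=4$ and
\[ \sigma_0^*=2i-j,\quad\sigma_1^*=-ij,\quad\sigma_2^*=-j,\quad\sigma_3^*=2-ij\:. \]
Let $a=9973$, $t=10$ and $u=0$.
The decimal digits of $a$ give
\[ y=18+6i-12j-16ij,\quad\mbox{while}\quad w(10)=990+99i+200j+20ij\:. \]
The product $z=y\,w(10)$ has trace $4\cdot9973$ and norm $760\cdot101^3$.
So $-z^2/\nrd(z)\in\SU(V)$ is congruent to $1$ modulo $9973$, and the level $9973$ has been traded for the levels $760$ and $101$.
\end{example}

\end{document}
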